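\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wheel}{\circlearrowright}
\newcommand{\Surf}{\mathtt{Surf}}
\newcommand{\Surfoc}{\mathtt{Surf}^{\mathrm{oc}}}
\newcommand{\Bord}{\mathtt{Bord}}
\newcommand{\Spc}{\mathtt{Spc}}
\newcommand{\Gr}{\mathtt{Gr}}
\newcommand{\Rib}{\mathtt{Rib}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Ass}{\mathsf{Ass}}
\newcommand{\Cyc}{\mathsf{Cyc}}
\newcommand{\Wh}{\mathsf{Wh}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
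\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Psh}{Psh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}

\title{On state sums and the wheeled prop of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the infinity wheeled prop generated by the associative operad.
Inverting a single operation, the trace form, produces the moduli spaces of all compact oriented surfaces.
Equivalently, surfaces form the free symmetric monoidal $\infty$-category on a strongly separable algebra.
Finally, we show that the center of this algebra generates a full copy of the two-dimensional bordism category, and that every two-dimensional topological field theory is a state sum in a fully faithful extension of its target.
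\end{abstract}

\keywords{Wheeled prop, infinity properad, strongly separable algebra, state sum, ribbon graph, moduli space of surfaces, topological field theory.}

\maketitle

\section{Introduction}

Wheeled props and wheeled properads \cite{mms} describe algebraic structures whose axioms involve traces.
Their up-to-homotopy versions were developed by Hackney, Robertson, and Yau \cite{hry,hry18} in terms of categories of graphs.
One reason for wanting such a theory is that many important examples have non-discrete spaces of operations, and the foremost of these is made of moduli spaces of surfaces.
A basic question is whether this example, like its set of components, has an algebraic presentation.
We show that it does. All that is needed is the associative operad, traces, and the inverse of one operation.

Let $A$ be an associative (that is, $E_1$) algebra in a symmetric monoidal $\infty$-category, and suppose that its underlying object is dualizable.
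The \textbf{trace form} of $A$ is the pairing
\[
 \kappa\colon A\otimes A\to\one,\qquad \kappa(a,b)=\tr(x\mapsto abx).
\]
We call $A$ \textbf{strongly separable} if $\kappa$ is nondegenerate.
This is a property of $A$, and it can be tested in the homotopy category.
In vector spaces, such an algebra is the input for the state sum of Bachas--Petropoulos and Fukuma--Hosono--Kawai \cite{bp,fhk}.
One triangulates a surface, places the multiplication on each triangle and the inverse of $\kappa$ on each edge, and contracts.
Independence of the triangulation is checked on Pachner moves.
That argument concerns one surface at a time, and gives no information about families of surfaces.

Let $\Surf$ be the symmetric monoidal $\infty$-category whose objects are finite disjoint unions of oriented intervals, and whose morphisms are compact oriented surfaces with boundary divided into input and output edges.
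Composition glues edges; see Definition \ref{def surf}.
Polygons make the interval into an associative algebra.

\begin{theorem}\label{main}
For every symmetric monoidal $\infty$-category $\C$, evaluation at the interval is an equivalence from $\Fun^\otimes(\Surf,\C)$ to the space of strongly separable algebras in $\C$.
\end{theorem}

Here the space of strongly separable algebras is a union of components of the maximal subgroupoid of $\Alg(\C)$.
To restate the theorem, let $\Ass^\wheel$ be the infinity wheeled prop freely generated by the associative operad.
Then
\[
 \Ass^\wheel[\kappa^{-1}](m;n)\simeq\coprod_{[S]}B\Diff_\partial(S),
\]
where $S$ runs over the compact oriented surfaces with $m$ input edges and $n$ output edges, and diffeomorphisms preserve orientation.
For instance, the connected part of $\Ass^\wheel(0;0)$ is just $BSO(2)$.
After $\kappa$ is inverted, it becomes $\coprod_{g\geq0}B\Diff(\Sigma_g)$, the moduli space of all closed connected oriented surfaces.
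No punctures, stabilization, or rationalization are involved.

As a consequence we obtain an algebraic description of $\Bord_2$, the $\infty$-category of closed oriented $1$-manifolds and oriented bordisms.

\begin{theorem}\label{closed}
\leavevmode
\begin{enumerate}
\item There is a fully faithful symmetric monoidal functor from $\Bord_2$ to the idempotent completion of $\Surf$, taking the circle to the center of the interval.
In particular, a strongly separable algebra $A$ in an idempotent complete $\C$ determines a field theory $Z_A\colon\Bord_2\to\C$.
\item Let $Z\colon\Bord_2\to\C$ be any symmetric monoidal functor.
Then there are a fully faithful symmetric monoidal functor $j\colon\C\to\C'$, with $\C'$ idempotent complete, and a strongly separable algebra $A$ in $\C'$ such that $jZ\simeq Z_A$.
\end{enumerate}
\end{theorem}

Let us compare these statements with earlier work.
For ordinary categories, Lauda and Pfeiffer extended the state sum to open-closed surfaces and to targets other than vector spaces \cite{lp}.
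The homotopical results are for surfaces with free boundary.
Costello classified open field theories in rational chain complexes by Calabi--Yau structures \cite{costello}, and Giansiracusa identified the corresponding derived modular envelope in spaces \cite{giansiracusa}.
Barkan, Steinebrunner, and Zhang extend open theories in an $\infty$-category with suitable colimits to those bordisms in which every component has incoming or free boundary \cite{bsz}.
Closed surfaces lie outside the scope of these results.
For $\Bord_2$ itself, the program described in \cite{steinebrunner} gives an obstruction theory with one stage for each genus.
The existence of $Z_A$ is predicted by the two-dimensional cobordism hypothesis \cite{lurie}, which we do not use.

The proof has three steps.
We first resolve $\Surf$ by categories of surfaces with chains of marked points.
We then use ribbon graphs to find a universal property for each term of the resolution.
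Finally, we observe that the resolution imposes a single condition: the trace of a Calabi--Yau algebra must agree with the trace of its regular representation.
In ordinary categories this is the condition that holes can be closed, which appears in \cite{dw}.

The universal property of the zeroth term is a form of the classification of open theories announced by Barkan and Steinebrunner (see the introduction of \cite{bsz}), and we claim no priority for it.
We give a proof, since we need a version with marked points.
One step, Lemma \ref{roots}, adapts the comparison between cyclic operads and operadic modules due to Willwacher \cite{willwacher} and Arakawa--Carmona--Pratali \cite{acp}.

\begin{remark}
In \cite[\S2]{hry18} the exceptional loop is either discarded or kept as an object without nontrivial automorphisms.
Here it carries its full symmetry group, as it must if wheeled props are to describe dualizable objects in $\infty$-categories.
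We therefore model wheeled props as functors on the one-dimensional bordism category.
No comparison with Segal presheaves is needed or claimed.
\end{remark}

From now on, `category' means $\infty$-category, `monoidal' means symmetric monoidal, and all (co)limits and fibers are homotopical.
We write $\Spc$ for the category of spaces, $\Map^\otimes$ for spaces of monoidal functors, and $|-|$ for classifying spaces and geometric realizations.
Apart from \cite{ha} and classical surface topology, the main inputs are the one-dimensional cobordism hypothesis and Hatcher's theorem on arc complexes. Both are stated below.

\section{Wheeled props and graphs}\label{sec:props}

Let $\B^+$ and $\B$ be the oriented and unoriented one-dimensional bordism categories.
Their objects are signed finite sets and finite sets, respectively.
A component of one of their mapping spaces is contractible if the bordism contains no circle.

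\begin{definition}
A \textbf{wheeled prop} is a lax monoidal functor $W\colon\B^+\to\Spc$.
Its value on $m$ negative and $n$ positive points is written $W(m;n)$.
A \textbf{circuit algebra} is a lax monoidal functor $\B\to\Spc$.
\end{definition}

In the strict setting this agrees with the usual notion of wheeled prop \cite{dhr}.
Let $B$ be either $\B^+$ or $\B$.
A monoidal functor $F\colon B\to\C$ gives a lax monoidal functor $\End_F=\Map_\C(\one,F(-))$.
The following is standard.

\begin{lemma}\label{rigid}
The functor $F\mapsto\End_F$, defined on monoidal categories under $B$, has a fully faithful left adjoint $W\mapsto\langle W\rangle$.
Its image consists of the essentially surjective functors out of $B$.
\end{lemma}

\begin{proof}
Duality identifies $B$ with $B^{\op}$, so we may regard $W$ as a commutative algebra in the presheaf category $\Psh(B)$.
By \cite[\S4.8.5]{ha}, $W\mapsto\Mod_W(\Psh(B))$ is a fully faithful functor to presentably monoidal categories under $\Psh(B)$, and its right adjoint takes $\Psh(\C)$ to $\End_F$.
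Let $\langle W\rangle$ be the full subcategory of free modules on representables.
These corepresent a jointly conservative family of colimit-preserving functors, so $\Psh(\langle W\rangle)\simeq\Mod_W(\Psh(B))$.
This gives the adjunction.
The counit $\langle\End_F\rangle\to\C$ is an equivalence on maps out of the unit, hence is fully faithful by duality.
\end{proof}

The \textbf{one-dimensional cobordism hypothesis} \cite{lurie,harpaz} states that evaluation at a point is an equivalence from $\Map^\otimes(\B^+,\C)$ to the space of dualizable objects of $\C$.
Thus a dualizable object $V$ has an endomorphism wheeled prop, with $\End_V(m;n)=\Map(V^{\otimes m},V^{\otimes n})$.

\begin{lemma}\label{unoriented}
Evaluation at the arc with two outgoing ends identifies the fiber of $\Map^\otimes(\B,\C)\to\Map^\otimes(\B^+,\C)$ over $V$ with the space of nondegenerate points of $\End_V(2;0)^{h\Sigma_2}$.
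\end{lemma}

\begin{proof}
Let $\B^{(n)}$ be the category of $1$-dimensional bordisms carrying $n+1$ orientations.
Every $1$-manifold is orientable.
So, in each degree of the Segal spaces defining these categories, $\B^{(\bullet)}$ is the \v Cech nerve of a surjection onto $\B$, and $|\B^{(\bullet)}|\simeq\B$.
On the other hand, $\B^{(n)}$ is a coproduct of $2^n$ copies of $\B^+$, and $\B^{(\bullet)}$ is the bar construction for the action of $\Sigma_2$ by reversal of orientation.
Hence $\Map^\otimes(\B,\C)\simeq\Map^\otimes(\B^+,\C)^{h\Sigma_2}$.

Now $\Map^\otimes(\B^+,\C)$ is the space of triples $(V_+,V_-,c)$, where $c\colon\one\to V_+\otimes V_-$ exhibits a duality, and $\Sigma_2$ exchanges the two objects.
A fixed point is an object $V_-$ together with a nondegenerate point of $\Map(\one,V_-\otimes V_-)^{h\Sigma_2}$.
\end{proof}

\subsection{Trees and envelopes}

We regard a bordism $J_1\amalg\dots\amalg J_k\to J$ in $\B$ as a graph with set of legs $J$ and with $k$ vertices, the $i$th of which has set of half-edges $J_i$.
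The exceptional edge and the exceptional loop, which have no vertices, may occur as components.
Composition in the colored operad underlying $\B$ is then graph substitution.
For $\B^+$ the graphs are directed.

\begin{definition}\label{def operads}
Let $\cT$ be the suboperad of $\B$ whose operations are the trees, including the exceptional edge.
Let $\cP$ be the following colored operad.
A color is a finite set with at most one distinguished element, called the \textbf{root}.
An operation is a tree satisfying the relevant condition below.
\begin{enumerate}
\item If the output color has a root, then every vertex has a root, and all of these point toward the root leg.
\item If the output color has no root, then the tree has a \textbf{sink}. This is either an unrooted vertex or an edge (possibly a leg), such that all other vertices have roots pointing toward it.
\end{enumerate}
The sink is determined by the roots.
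Let $\cP^+\subset\cP$ be the suboperad in which sinks are required to be vertices, and let $\cO\subset\cP^+$ be the full suboperad on the rooted colors.
\end{definition}

All of these are operads in sets.
Giving roots the positive sign and all other half-edges the negative sign, we obtain a commutative diagram
\[
\begin{tikzcd}
\cO \rar & \cP^+ \arrow[rr] \dar & & \B^+ \dar\\
 & \cP \rar & \cT \rar & \B.
\end{tikzcd}
\]
An $\cO$-algebra in $\Spc$ is a one-colored $\infty$-operad.
A $\cP^+$-algebra is a pair $(O,M)$ consisting of an operad and a right module over it.
For example, $\End_V$ restricts to the pair $(\End_V(-;1),\End_V(-;0))$.

\begin{lemma}\label{pairs}
\leavevmode
\begin{enumerate}
\item A $\cP$-algebra is the same as a pair $(O,M)$ together with a point of $M(2)^{h\Sigma_2}$, namely the value of the exceptional edge.
\item The pair $(O,\varnothing)$ is free on the $\cO$-algebra $O$, and $(O,\coprod_iM_i)$ is the coproduct of the pairs $(O,M_i)$ under $(O,\varnothing)$.
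\end{enumerate}
\end{lemma}

\begin{proof}
Both structures in (1) are monadic over pairs of symmetric sequences.
The comparison map of monads is an equivalence, because a tree with a sink edge is the same as a tree with a bivalent sink vertex.
An operation of $\cP^+$ has exactly one unrooted input if its output is unrooted, and none otherwise.
This proves (2) for free pairs, and the general case follows by taking bar resolutions.
\end{proof}

Let $\varphi\colon\mathcal Q\to B$ be a map in the diagram above from one of the four operads of trees, and let $D$ be a $\mathcal Q$-algebra.
The left adjoint $\varphi_!$ to restriction is an operadic left Kan extension \cite[\S3.1.3]{ha}. It is given by
\begin{equation}\label{kan}
 \varphi_!D(J)\simeq|\Gr(D;J)|,
\end{equation}
where $\Gr(D;J)$ is the following category of elements.
An object is a graph with legs $J$, directed if $B=\B^+$, together with a color of $\mathcal Q$ and a label in $D$ at each vertex.
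A morphism $G\to G'$ exhibits $G$ as the result of substituting an operation of $\mathcal Q$ into each vertex $v$ of $G'$, and identifies the label of $v$ with the composite of the labels over $v$.
Thus morphisms contract subtrees and insert bivalent vertices.
These two kinds of map are opposite to the inner dioperadic cofaces and the codegeneracies of \cite{hry,hry18}, and we will use them one after the other to simplify categories of graphs.

Let $\Ass$ be the unital associative operad, and define $\Ass^\wheel=\varphi_!\Ass$ for $\varphi\colon\cO\to\B^+$.
Write $\Alg^d(\C)$ for the space of associative algebras in $\C$ whose underlying object is dualizable.

\begin{lemma}\label{envelope}
There is a natural equivalence $\Map^\otimes(\langle\Ass^\wheel\rangle,\C)\simeq\Alg^d(\C)$.
\end{lemma}

\begin{proof}
By adjunction, the left side is the space of dualizable objects $V$ equipped with an operad map $\Ass\to\End_V(-;1)$.
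It remains to match this with the definition of algebra in \cite{ha}.

Let $O$ be an operad in sets with free symmetric group actions, and let $L(O)$ be the monoidal category classifying dualizable $O$-algebras in that sense.
In $\varphi_!O(m;n)$, the components of \eqref{kan} consisting of forests are contractible, as one sees by contracting each tree.
They form a copy of the ordinary prop generated by $O$.
This gives a functor $L(O)\to\langle\varphi_!O\rangle$ under $\B^+$, natural in $O$.
If $O$ is free on operations of arities $n_i$, it is an equivalence, since both sides classify a dualizable $V$ with a point of $\prod_i\Map(V^{\otimes n_i},V)$.
The operad $\Ass$ is the realization of its cotriple resolution by such free operads, both as an $\cO$-algebra and, by the comparison with simplicial operads \cite{cm,chh}, as an $\infty$-operad.
Both constructions preserve this colimit.
\end{proof}

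\section{A resolution of the category of surfaces}\label{sec:resolution}

In this section we define $\Surf$ and write it as a geometric realization.
We use topological manifolds, since their gluings and cones are functorial.
In dimensions at most two, diffeomorphism groups and homeomorphism groups have the same homotopy type, so this has no effect on the statements in the introduction.

\begin{definition}\label{def surf}
Let $M$ and $N$ be compact oriented $1$-manifolds.
A \textbf{polygonal bordism} from $M$ to $N$ is a compact oriented surface $S$ with a continuous surjection $\overline M\amalg N\to\partial S$.
We require that it restrict to an orientation-preserving homeomorphism from the interior onto the complement of a finite set, whose points are the \textbf{corners} of $S$.
The composite of $S\colon M\to N$ and $S'\colon N\to L$ is the pushout $S\cup_NS'$.
\end{definition}

Each corner is the image of exactly two endpoints.
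In a composite, the corners are therefore identified in chains and in cycles.
A chain gives a corner of the composite.
A cycle gives an interior point, which we call a \textbf{new vertex}.
In particular, the composite is again a surface.

Strings of composable polygonal bordisms and their homeomorphisms form topological groupoids.
Their classifying spaces form a semi-simplicial Segal space, in which cylinders and bigons are weak units.
As for other bordism categories (see \cite{haugseng} and \cite[\S2]{bsz}), this defines a category $\Surfoc$, monoidal under disjoint union, with mapping spaces $\coprod_{[S]}B\Homeo_\partial(S)$.
We let $\Surf$ be the full subcategory on the disjoint unions of intervals.

\begin{definition}
For $n\geq0$, the monoidal category $\Surf_n$ has the same objects as $\Surf$.
A morphism is a polygonal bordism $S$ together with a chain
\[
 P_0\subseteq P_1\subseteq\dots\subseteq P_n
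\]
of finite subsets of its interior, such that $P_0$ meets every closed component of $S$.
Homeomorphisms are required to preserve each $P_i$.
In a composite, the new vertices are added to every $P_i$.
The points of $P_0$ are called \textbf{holes}, and the points of $P_i\setminus P_{i-1}$ are called \textbf{marks of color $i$}.
\end{definition}

Reindexing chains makes $\Surf_\bullet$ into a simplicial monoidal category, augmented over $\Surf$.
The face $d_1\colon\Surf_1\to\Surf_0$ forgets the marks, while $d_0$ turns them into holes.

There is a monoidal functor $\B\to\Surf_0$ which takes the point to the interval.
It takes a connected $1$-manifold to its unreduced suspension, with the two cone points indexed by the two orientations of the $1$-manifold. This surface is canonically oriented.
Thus an arc becomes a bigon, and a circle becomes a sphere whose two poles are declared to be holes.
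Let $X_n$ and $X$ be the circuit algebras associated to the resulting functors $\B\to\Surf_n$ and $\B\to\Surf$.
By Lemma \ref{rigid}, we have $\Surf_n\simeq\langle X_n\rangle$ and $\Surf\simeq\langle X\rangle$.

\begin{proposition}\label{resolution}
The augmentation $|X_\bullet|\to X$ is an equivalence.
Consequently,
\[
 \Map^\otimes(\Surf,\C)\simeq\Tot\Map^\otimes(\Surf_\bullet,\C).
\]
\end{proposition}

\begin{proof}
Realizations of circuit algebras are computed objectwise.
By isotopy extension, the fiber of $X_n(J)\to X(J)$ over $S$ is the space of allowed chains in $S$, topologized as a disjoint union of configuration spaces of colored points.
So the fiber of $|X_\bullet(J)|\to X(J)$ is the classifying space of a topological poset of finite subsets of $S$.
This poset is a product over the components of $S$, and we may assume that $S$ is connected.
If $S$ has boundary, then the empty set is a least element.

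Suppose that $S$ is closed.
For an open set $U\subseteq S$, let $K(U)$ be the topological poset of nonempty finite subsets of $U$. We must show that $|K(S)|$ is contractible.
Choose an infinite subset $Q\subset S$, and let $E$ be the discrete poset of its nonempty finite subsets.
In each simplicial degree, the nerves of the posets $K(S\setminus\{x\})$ for $x\in Q$ form an open cover of the nerve of $K(S)$.
Hence
\[
 \colim_{F\in E^{\op}}|K(S\setminus F)|\longrightarrow|K(S)|
\]
is an equivalence.
By Thomason's formula, applied to the opposite posets, the source is the classifying space of the topological poset of disjoint pairs $(F,P)\in E\times K(S)$, ordered by inclusion in both variables. The map is $(F,P)\mapsto P$.
The inclusions $P\subseteq P\cup F\supseteq F$ give a homotopy from this map to one that factors through the contractible space $|E|$.
Thus $|K(S)|$ is contractible.

The second statement follows from the first and Lemma \ref{rigid}, by working fiberwise over $\Map^\otimes(\B,\C)$.
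\end{proof}

\section{A universal property of \texorpdfstring{$\Surf_n$}{Surf n}}\label{sec:ribbon}

The aim of this section is to show that $X_n$ is freely generated by its simplest elements.

\begin{definition}
A \textbf{cell} is an element of $X_n(J)$ which has at most one mark, and which is a disk without holes if $J\neq\varnothing$, or a sphere with exactly one hole if $J=\varnothing$.
Let $\Cyc(J)$ be the space of unmarked cells.
\end{definition}

For $J\neq\varnothing$, the Alexander trick identifies $\Cyc(J)$ with the set of cyclic orders on $J$. For $J=\varnothing$ we have $\Cyc(\varnothing)\simeq BSO(2)$.
If cells are glued along a tree and at most one of them is marked, then the result is a cell.
So there is a $\cP$-subalgebra $D_n$ of $X_n$ which consists of the unmarked cells at each rooted color, and of all cells at each unrooted color.
A cyclic order on a rooted set is a linear order on the complement of the root, so the rooted part of $D_n$ is $\Ass$.
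Forgetting the mark is an equivalence from the cells with a mark of color $i$ to $\Cyc$, since its fibers are open disks.
Thus, as a $\cP^+$-algebra,
\begin{equation}\label{Dn}
 D_n\simeq\bigl(\Ass,\ \Cyc\times\{0,1,\dots,n\}\bigr),
\end{equation}
where the index $0$ corresponds to unmarked cells.
The exceptional edge acts as the unmarked bigon.

\begin{proposition}\label{free}
For $\varphi\colon\cP\to\B$, the map $\varphi_!D_n\to X_n$ is an equivalence.
\end{proposition}

Regard $X_n$ as a $\cT$-algebra, and let $\Rib(J)\subset\Gr(X_n;J)$ be the full subcategory of graphs all of whose labels are cells.
These are ribbon graphs in which some vertices are marked.
Gluing the labels defines a functor $G\mapsto S(G)$ to the space $X_n(J)$.
By \eqref{kan}, the map of the proposition is the composite
\[
 |\Gr(D_n;J)|\longrightarrow|\Rib(J)|\longrightarrow X_n(J),
\]
where the first map forgets roots.
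We show that both maps are equivalences.
For the first we use the following criterion, which is a weak form of a theorem of Mazel-Gee \cite{mg}.

\begin{lemma}\label{criterion}
Let $q\colon\mathcal A\to\mathcal B$ be a functor.
Suppose that for every $\sigma\colon[m]\to\mathcal B$, the category of lifts of $\sigma$ to $\mathcal A$ has contractible classifying space.
Then $|q|$ is an equivalence.
\end{lemma}

\begin{proof}
Let $Y_{m,k}$ be the space of functors $[m]\times[k]\to\mathcal A$ for which $q$ inverts the arrows in the second direction.
The hypothesis says that $|Y_{m,\bullet}|\simeq\Map([m],\mathcal B)$, so $|Y|\simeq|\mathcal B|$.
For fixed $k$, the simplicial space $Y_{\bullet,k}$ is the nerve of a full subcategory of $\Fun([k],\mathcal A)$, in which the constant functors form a reflective subcategory.
Hence $|\mathcal A|=|Y_{\bullet,0}|\to|Y|$ is an equivalence.
\end{proof}

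\begin{lemma}\label{roots}
The map $|\Gr(D_n;J)|\to|\Rib(J)|$ is an equivalence.
\end{lemma}

\begin{proof}
Let $G_0\to\dots\to G_m$ be a chain in $\Rib(J)$.
A lift is a choice of roots at some of the unmarked vertices of the $G_i$, such that every substituted tree satisfies Definition \ref{def operads}.
The lifts form a finite poset, in which $\rho\leq\rho'$ if $\rho'$ is obtained from $\rho$ by forgetting some roots.
It is a product, over the vertices $v$ of $G_m$, of the posets $L(v)$ of choices at $v$ and at all vertices lying over $v$.
By Lemma \ref{criterion} it suffices to show that $L(v)$ is contractible, which we do by induction on $m$.
Note that a root at a vertex forces the choices at all vertices over it.

If $m=0$, then leaving $v$ unrooted is a greatest element.
Suppose that $m>0$, and let $T$ be the tree which is substituted into $v$ to form $G_{m-1}$.
If $v$ is marked, then the marked vertex $w$ of $T$ must be its sink, so $L(v)\cong L(w)$.

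Suppose that $v$ is unmarked.
Forgetting the root of $v$ is a deformation retraction of $L(v)$ onto the subposet $L'$ where $v$ is unrooted.
If $T$ is the exceptional edge, then $L'$ is a point.
Otherwise, for a vertex $w$ of $T$, let $L_w\subseteq L'$ consist of the choices in which every other vertex of $T$ has a root pointing toward $w$.
Every choice at $w$ is then allowed: the sink is $w$ if $w$ is unrooted, and it is the edge containing the root of $w$ otherwise.
So $L_w\cong L(w)$, which is contractible.
The $L_w$ are downward closed and cover $L'$, so their nerves cover the nerve of $L'$.
For $w\neq w'$, the intersection $L_w\cap L_{w'}$ is a point if $w$ and $w'$ are adjacent, and is empty otherwise.
Triple intersections are empty.
Hence $|L'|$ is homotopy equivalent to the tree $T$.
\end{proof}

We now turn to the second map.
Let $S$ be a connected element of $X_n(J)$, and let $V$ be the nonempty set of its corners and holes.
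An \textbf{arc} in $S$ has its endpoints in $V$, and is otherwise embedded and disjoint from $\partial S$, the holes, and the marks.
It is \textbf{essential} if it does not cut off an unmarked cell with one or two edges.
An \textbf{arc system} is a set of isotopy classes of essential arcs, which have representatives that are disjoint away from their endpoints.
A theorem of Hatcher \cite{hatcher}, extending work of Harer \cite{harer}, states that \emph{the poset of nonempty arc systems is contractible if $S$ is not a cell}.
(To match his conventions, replace each mark by a boundary circle disjoint from $V$.)
Let $\cF(S)$ be the poset of arc systems which \textbf{fill} $S$, meaning that they cut it into cells.
The following consequence is well known.

\begin{lemma}\label{filling}
The poset $\cF(S)$ is contractible.
\end{lemma}

\begin{proof}
We induct on the maximal size of an arc system.
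If $S$ is a cell, then the empty system is a least element.
Otherwise $\cF(S)$ is contained in the poset of nonempty systems.
For a nonempty system $\sigma$, the filling systems containing $\sigma$ form the product of the posets $\cF(S')$, where $S'$ runs over the components of $S$ cut along $\sigma$.
This product is contractible by induction.
By Quillen's Theorem A, $\cF(S)$ is equivalent to the poset of all nonempty systems.
\end{proof}

\begin{lemma}\label{ribbon}
The map $|\Rib(J)|\to X_n(J)$ is an equivalence.
\end{lemma}

\begin{proof}
Morphisms of graphs induce bijections on connected components, and the components of $G$ correspond to those of $S(G)$.
Both sides are therefore built from their connected parts by the same products and homotopy symmetric powers.
It is enough to work over the component of a connected surface $S$.
Note that the complement of the holes and corners in $S(G)$ is homotopy equivalent to $G$.

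First let $S$ be a cell.
The graphs over $S$ are then trees with at most one mark.
Contracting the whole tree is a reflection onto the subcategory of corollas, which maps by an equivalence to the component of $S$.

Now suppose that $S$ is not a cell.
Then no graph over $S$ has a vertex of valence zero, so all labels lie in discrete spaces.
Call an edge of $G$ \emph{hanging} if it separates $G$ and one of the two sides is a tree without legs or marks.
Contracting all hanging edges gives a morphism $G\to G^p$ to a graph without hanging edges.
If $G'$ has no hanging edges, then any morphism $G\to G'$ contracts all hanging edges of $G$, since one that survived would give a hanging edge of $G'$.
So the morphism factors uniquely through $G^p$, and the graphs without hanging edges form a reflective subcategory.
They have no unmarked univalent vertices.

Call such a graph \emph{reduced} if it also has no unmarked bivalent vertices.
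Erasing these vertices from a graph $G$ without hanging edges gives a reduced graph $G^r$ and a morphism $G^r\to G$.
Let $H$ be reduced.
A tree with two legs and at least one vertex has a vertex of valence at most two.
So a morphism $H\to G$ must substitute the exceptional edge into every unmarked bivalent vertex of $G$.
This shows that $\Map(H,G^r)\simeq\Map(H,G)$, so the reduced graphs form a coreflective subcategory.
We may therefore restrict to reduced graphs.

If $S$ is a sphere with two holes and no marks, then the only reduced graph over $S$ is the exceptional loop.
Its automorphism group is $O(2)$, which acts on the sphere through the standard inclusion $O(2)\subset SO(3)$.
This is an equivalence onto the group of orientation-preserving homeomorphisms that preserve the pair of poles, as required.

In all remaining cases, $S$ is neither a sphere with fewer than three distinguished points nor a torus with none.
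The components of its homeomorphism group are then contractible \cite{hamstrom}, so the component of $S$ in $X_n(J)$ is the classifying space of its mapping class group.
The fiber over $S$ is the classifying space of the category of pairs consisting of a reduced graph $G$ and an isotopy class of homeomorphisms $S(G)\to S$, compatible with the boundary, the holes, and the marks.
The arcs along which the cells of $S(G)$ were glued give a filling system in $S$.
They are essential and pairwise non-isotopic because $G$ is reduced.
Conversely, a filling system has a reduced dual graph, and contracting edges corresponds to deleting arcs.
This is the usual duality between ribbon graphs and arc systems, and it identifies the category of pairs with $\cF(S)^{\op}$.
Now apply Lemma \ref{filling}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
This follows from Lemmas \ref{roots} and \ref{ribbon}.
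\end{proof}

The inclusion $\Ass\subset X_0$ gives a monoidal functor $\langle\Ass^\wheel\rangle\to\Surf_0$, and hence a map from the constant simplicial object $\langle\Ass^\wheel\rangle$ to $\Surf_\bullet$.
For $A\in\Alg^d(\C)$, let $Y^\bullet(A)$ be the fiber over $A$ of the resulting map of cosimplicial spaces
\[
 \Map^\otimes(\Surf_\bullet,\C)\longrightarrow\Alg^d(\C).
\]
Let $\Tr(A)$ be the space of right $\Ass$-module maps $\Cyc\to\End_A(-;0)$.
Its points are the \textbf{cyclic traces} on $A$.
Let $\Tr^{\mathrm{nd}}(A)\subseteq\Tr(A)$ be the union of the components on which the bigon is sent to a nondegenerate pairing.

\begin{corollary}\label{levels}
Restriction to the unmarked cells and to the cells with a mark of each color gives an equivalence
\[
 Y^n(A)\simeq\Tr^{\mathrm{nd}}(A)\times\Tr(A)^{n}.
\]
\end{corollary}

\begin{proof}
By Lemmas \ref{rigid} and \ref{unoriented}, a monoidal functor $\Surf_n\to\C$ amounts to a dualizable object $V$, a nondegenerate point $e\in\End_V(2;0)^{h\Sigma_2}$, and a map from $X_n$ to the circuit algebra determined by $(V,e)$.
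By Proposition \ref{free}, this last map amounts to a map of $\cP$-algebras out of $D_n$.
By Lemma \ref{pairs} and \eqref{Dn}, that is an algebra structure on $V$, cyclic traces $\lambda_0,\dots,\lambda_n$, and a path in $\End_V(2;0)^{h\Sigma_2}$ from the value of $\lambda_0$ on the bigon to $e$.
The space of choices of $e$ together with this path is contractible if $\lambda_0$ is nondegenerate, and is empty otherwise.
\end{proof}

\section{Inverting the trace form}\label{sec:trace}

It remains to understand the face map which turns a mark into a hole.
Identify $\Cyc$ with the module of marked cells in $X_1$, and let
\[
 h\colon\Cyc\longrightarrow X_0
\]
be the right $\Ass$-module map given by $d_0$.
The key point is that $h$ can be expressed in terms of the multiplication and wheels alone.

\begin{lemma}\label{wheel}
As a map of right $\Ass$-modules, $h$ factors as
\[
 \Cyc\xrightarrow{\ \tau\ }\Ass^\wheel(-;0)\longrightarrow X_0,
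\]
where $\tau$ takes the bigon to the trace form.
\end{lemma}

\begin{proof}
By \eqref{kan}, $\Ass^\wheel(J;0)$ is the classifying space of a category of directed graphs.
Each vertex has one output and a linearly ordered set of inputs, and all legs are inputs.
A connected graph of this kind has exactly one cycle, which is directed and may be the exceptional loop.
At a vertex of the cycle, each other input lies either to the left or to the right of the input belonging to the cycle.
Consider the connected graphs in which every leg is joined to the cycle from the left.
They form a union of components $\Wh(J)\subseteq\Ass^\wheel(J;0)$, and $\Wh$ is a right submodule.

We first compute $\Wh(J)$, arguing as in Lemma \ref{ribbon}.
Contracting all internal edges off the cycle is a reflection onto the graphs whose vertices all lie on the cycle.
Erasing the vertices without legs is then a coreflection.
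If $J=\varnothing$, what remains is the exceptional directed loop, so $\Wh(\varnothing)\simeq BSO(2)$.
If $J\neq\varnothing$, an object of the remaining category is a cyclic order on $J$, together with the nonempty set of gaps in this order at which the cycle has an edge.
For a fixed cyclic order, these form the opposite of the poset of nonempty subsets of a nonempty set, which is contractible.
So $\Wh(J)$ is equivalent to the set of cyclic orders on $J$.

For a graph $G$ in $\Wh(J)$, the surface $S(G)\in X_0(J)$ is a disk with one hole if $J\neq\varnothing$, and a sphere with two holes if $J=\varnothing$.
In either case the face to the right of the cycle contains no leg, so it determines one of the holes.
Declaring this hole to be a mark gives a marked cell, whose image under $h$ is $S(G)$.
This choice is preserved by morphisms of graphs and by the action of $\Ass$.
The fibers of $h$ are discrete, being sets of choices of a hole, so no further coherence is required.
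We obtain a module map $\Wh\to\Cyc$ over $X_0$.

For $J\neq\varnothing$ this map is a bijection on cyclic orders.
For $J=\varnothing$ it is induced by the action of $SO(2)$ by rotations on a sphere with two labeled poles.
So it is an equivalence, and we let $\tau$ be its inverse.
The space $\Wh(2)$ is connected, and contains the graph obtained from the operation $(a,b,x)\mapsto abx$ by joining the output to the last input.
This graph is the trace form.
\end{proof}

For $A\in\Alg^d(\C)$, composing $\tau$ with the structure map $\Ass^\wheel\to\End_A$ gives a cyclic trace $\tau_A\in\Tr(A)$.
It is the trace of the regular representation, and it lies in $\Tr^{\mathrm{nd}}(A)$ exactly when $A$ is strongly separable.

\begin{proof}[Proof of Theorem \ref{main}]
Every object of $\Surf$ is dualizable, so every monoidal natural transformation between functors out of $\Surf$ is invertible.
Thus $\Fun^\otimes(\Surf,\C)=\Map^\otimes(\Surf,\C)$.
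By Proposition \ref{resolution}, the fiber of
\[
 \Map^\otimes(\Surf,\C)\longrightarrow\Alg^d(\C)
\]
over $A$ is the totalization of $Y^\bullet=Y^\bullet(A)$.
We must show that it is contractible if $A$ is strongly separable, and empty otherwise.

There are $n$ surjections $[n]\to[1]$.
The corresponding degeneracies $\Surf_1\to\Surf_n$ give all marks the color $i$, for $i=1,\dots,n$.
So by Corollary \ref{levels}, they induce an equivalence
\[
 Y^n\simeq Y^1\times_{Y^0}\dots\times_{Y^0}Y^1.
\]
By the epi-mono factorization in $\Delta$, the right side is the value at $[n]$ of the right Kan extension of $Y^\bullet|_{\Delta_{\leq1}}$.
Hence $Y^\bullet$ is right Kan extended from $\Delta_{\leq1}$, and
\[
 \Tot Y^\bullet\simeq\lim_{\Delta_{\leq1}}Y^\bullet\simeq Y^0\times_{Y^1}Y^0,
\]
where the pullback is taken along the two cofaces.

Under Corollary \ref{levels}, these cofaces are maps $\Tr^{\mathrm{nd}}(A)\to\Tr^{\mathrm{nd}}(A)\times\Tr(A)$.
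The one induced by forgetting marks is $\lambda\mapsto(\lambda,\lambda)$.
The other has first coordinate $\lambda$, and its second coordinate is the restriction along $h$ of the map $X_0\to\End_A$ classified by $\lambda$.
By Lemma \ref{wheel}, this restriction factors through the restriction to $\Ass^\wheel$.
That is constant on $Y^0$, by the definition of $Y^0$ as a fiber.
So the second coface is homotopic to $\lambda\mapsto(\lambda,\tau_A)$.

It follows that $\Tot Y^\bullet$ is the fiber of the inclusion $\Tr^{\mathrm{nd}}(A)\subseteq\Tr(A)$ over $\tau_A$.
Since this is an inclusion of components, the fiber is contractible if $\tau_A$ is nondegenerate, and is empty otherwise.
\end{proof}

Taking $\C=\langle W\rangle$ and passing to fibers over $\Map^\otimes(\B^+,\C)$ gives the formulation in terms of wheeled props.

\begin{corollary}
The wheeled prop $X|_{\B^+}$ of surfaces is the localization $\Ass^\wheel[\kappa^{-1}]$.
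In other words, for every wheeled prop $W$, the map
\[
 \Map(X|_{\B^+},W)\longrightarrow\Map(\Ass^\wheel,W)
\]
is the inclusion of those components on which the trace form is nondegenerate. \qed
\end{corollary}

\begin{remark}
Let $k$ be a commutative ring, with derived category $\mathcal D(k)$.
By Theorem \ref{main}, $\Fun(\Surf^{\op},\mathcal D(k))$ is the initial $k$-linear presentably monoidal category containing a strongly separable algebra.
The complex of universal operations $A^{\otimes m}\to A^{\otimes n}$ is therefore the complex of chains on the corresponding moduli space of surfaces.
For $k=\mathbb Q$, the universal scalars form the free graded commutative algebra on $\bigoplus_{g\geq0}H_*(B\Diff(\Sigma_g);\mathbb Q)$.
In particular, every nonzero rational homology class of the moduli space of curves $\mathcal M_g$ with $g\geq2$, stable or not, is a nonzero invariant of strongly separable algebras.
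\end{remark}

\section{Closed field theories}\label{sec:closed}

The full subcategory of $\Surfoc$ on the closed $1$-manifolds is $\Bord_2$.
We relate it to $\Surf$ as follows.

Let $\iota\colon S^1\to I$ be the cylinder whose outgoing boundary is parametrized by the quotient map $I\to S^1$, and let $\pi\colon I\to S^1$ be its mirror image.
Then $\pi\iota$ is the identity cylinder, so the circle is a retract of the interval.
The idempotent $\iota\pi$ is an annulus with one corner on each boundary circle.
Cutting along an arc between the two corners gives a square, with the two copies of the arc on opposite sides.
Thus, in the homotopy category, $\iota\pi$ is the operation
\[
 a\longmapsto\sum_i e_i\,a\,e^i,
\]
where $\sum_i e_i\otimes e^i$ denotes the copairing inverse to $\kappa$.
For an algebra in vector spaces this is the projection onto the center, as in \cite{lp}.
In general we call the retract that it defines the \textbf{center}.

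\begin{proof}[Proof of Theorem \ref{closed}]
Every object of $\Surfoc$ is a retract of an object of the full subcategory $\Surf$, so the two have the same idempotent completion.
The inclusion $i\colon\Bord_2\to\Surfoc$ thus gives the fully faithful functor in (1).
If $\C$ is idempotent complete, the functor $\Surf\to\C$ classified by $A$ extends uniquely to $\Surfoc$, and $Z_A$ is its restriction along $i$.

For (2), consider the adjunction
\[
 i_!\colon\Psh(\Bord_2)\rightleftarrows\Psh(\Surfoc)\colon i^*.
\]
The functor $i_!$ is monoidal and fully faithful, and $i^*$ preserves colimits.
The projection map $M\otimes i^*N\to i^*(i_!M\otimes N)$ is an equivalence when $M$ is dualizable.
Representables are dualizable and generate under colimits, so it is an equivalence for all $M$.
Hence this is an adjunction of presentable $\Psh(\Bord_2)$-modules with invertible unit, and it remains so after base change along $Z_!\colon\Psh(\Bord_2)\to\Psh(\C)$.
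It follows that the composite
\[
 j\colon\C\longrightarrow\Psh(\C)\longrightarrow\C'=\Psh(\C)\otimes_{\Psh(\Bord_2)}\Psh(\Surfoc)
\]
is fully faithful.
The category $\C'$ is presentable, hence idempotent complete.
By construction, the canonical functor $\Surfoc\to\C'$ restricts to $jZ$ on $\Bord_2$.
Its value on the interval is a strongly separable algebra $A$, and $jZ\simeq Z_A$ by Theorem \ref{main}.
\end{proof}

\begin{remark}
If $\C$ is presentably monoidal, the same proof works with $\C$ in place of $\Psh(\C)$.
In that case $j$ preserves colimits, and $\C'$ is stable or $k$-linear whenever $\C$ is.
Some enlargement of the target is necessary, since state sums in complex vector spaces produce only semisimple theories.
\end{remark}

We have considered only oriented surfaces.
There are also state sums for spin surfaces, whose input is a Frobenius algebra that need not be symmetric \cite{nr}.
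We expect that Theorem \ref{main} has an analogue for every two-dimensional tangential structure, but we have not proved this.

\end{document}
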